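# Sketching the Ulam distance within a factor 1+ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** How accurately can the edit distance of two permutations be estimated from short summaries that are computed separately? The best known sketches of polylogarithmic size lose a large constant factor. We give a $(1+\varepsilon)$-approximate sketch of $(\log n)^{O(\log(1/\varepsilon))}$ bits for every fixed $\varepsilon>0$. It can be computed in one pass over the permutation, within the same bound on the space and on the time per symbol. We also prove that $(\log n)^{\Omega(\log(1/\varepsilon))}$ bits are necessary, even for one-way communication. This determines the sketching, streaming and one-way complexity of the problem up to a constant factor in the exponent.

## 1 Introduction

The Ulam distance of two permutations $P,Q$ of $[n]$ is the least number of symbols that must be moved to turn $P$ into $Q$. It equals $n-\operatorname{lcs}(P,Q)$, where $\operatorname{lcs}$ is the length of a longest common subsequence. It is a standard distance between rankings and a central special case of edit distance. In the sketching model, two parties with shared randomness each compress one permutation, and a decoder estimates the distance from the two summaries. In the streaming model, the summaries must also be computed in one pass and small space. We study approximation schemes in both models.

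### 1.1 Related work

**Sketches for the Ulam distance.** Charikar and Krauthgamer [CK06] embedded the Ulam metric into $\ell_1$ with distortion $O(\log n)$, and [CGKK18] obtained the same distortion by min-hashing. Sketches of constant size must lose a factor $\Omega(\log n/\log\log n)$ [AK07]. The closest work to ours is by Andoni, Indyk and Krauthgamer [AIK09]. They gave an $O(1)$-approximate sketch and streaming algorithm of polylogarithmic size through an embedding into a product metric, which loses a large constant. To our knowledge this has remained the best guarantee in polylogarithmic space. Exact sketches are known for general edit distance [BZ16, JNW21, KS24], but their size grows at least linearly with the distance.

**Approximation schemes in other models.** If one permutation is known in advance, the problem becomes distance to monotonicity. It then has a $(1+\varepsilon)$-approximate streaming algorithm in space $O(\varepsilon^{-1}\log^2 n)$ [SS13]. Saks and Seshadhri [SS17] estimate the longest increasing subsequence within $\varepsilon n$ using polylogarithmically many adaptive queries. Both algorithms look up the rank of a symbol in the other permutation, which a sketch cannot do. With query access to both permutations, a $(1+\varepsilon)$-approximation of the distance $d$ takes time $\tilde O_\varepsilon(n/d+\sqrt n)$ [NSS17].

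**Lower bounds for high accuracy.** Newman and Varma [NV21] showed that estimating the longest increasing subsequence within $\varepsilon n$ requires $(\log n)^{\Omega(\log(1/\varepsilon))}$ nonadaptive queries. This does not restrict algorithms that read their whole input, as [SS13] demonstrates.

### 1.2 Our contributions

Our sketch works for all strings over $[n]$ without repeated symbols. For two such strings let
$$D=|P|+|Q|-2\operatorname{lcs}(P,Q)$$
be their insertion and deletion distance. For permutations, $D$ is twice the Ulam distance.

**Theorem 1.** *Let $0<\varepsilon\le 1/2$. There is a randomized sketch of*
$$2^{\operatorname{poly}(1/\varepsilon)}(\log n)^{O(\log(1/\varepsilon))}$$
*bits such that, from the sketches of $P$ and $Q$, one can compute $\hat D$ with $|\hat D-D|\le\varepsilon D$ with probability at least $9/10$. The sketch can be computed in one pass. The working space, the number of shared random bits, the time per symbol and the decoding time all obey the same bound.*

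**Theorem 2.** *Fix $0<\varepsilon\le 1/64$ and let $h=\lfloor\log_4(1/\varepsilon)\rfloor-2$. Every public-coin one-way protocol that estimates $D$ within $\varepsilon D$ with probability $2/3$ for all permutations $P,Q$ of $[n]$ uses $\Omega_\varepsilon((\log n)^h)$ bits.*

Sketches and one-pass algorithms yield one-way protocols. Thus, for every sufficiently small fixed $\varepsilon$, the complexity in all three models is $(\log n)^{\Theta(\log(1/\varepsilon))}$.

**Overview of the analysis.** We give each symbol a *view* in each string. This is a short subsequence obtained by sampling around the symbol at all scales, then around the sampled symbols, and so on for $t$ steps. A view contains no positions, so in expectation only $D\cdot(\log n)^{O(t)}$ symbols have different views in $P$ and $Q$. In Section 3 we recover both views for a random sample of these symbols. It then suffices to write the distance approximately as a sum of scores that are computable from the views and vanish when the views agree.

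To define the scores, we first cut the strings into pieces of total length $O(D)$ in Section 2. On a piece we can afford an additive error. Section 4 replaces its longest common subsequence by a recursion of sums and maxima on a tree whose sibling nodes are *disjoint* sets of symbols. The tree has height about $\log n$, so we cannot spend a sampling step on each level. Instead we use disjointness to reduce the error at all nodes at once by a factor $11/12$ in two sampling steps. Hence $t=O(\log(1/\varepsilon))$ suffices. Section 5 proves Theorem 1 and Section 6 proves Theorem 2. Deferred proofs are in the appendix.

Several ingredients are known. One step of a view is a bottom-$K$ version of Cohen's least-element lists [Coh97], and its stability under edits is the idea behind [CGKK18]. The test for cuts adapts the majority tests of [ACCL07, AIK09]. Our sketch subsamples at geometric rates and hashes into buckets [IW05], adds bucket contents without random signs as in [MOW21], and decodes isolated items as in [FIS05]. Sampling from a tree recursion for edit distance appears in [AKO10]. Improving an estimator by nested calls appears in [SS17] and, for optimal stopping, in [CG18], in both cases with polynomially many rounds in $1/\varepsilon$.

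## 2 Preliminaries

### 2.1 Notation

A *point* is a symbol that occurs in both strings. We write $p\prec z$ if $p$ precedes $z$ in both. Common subsequences are the *chains* of this partial order. Two incomparable points are *inverted*. We identify an interval of a string with its set of symbols. Logarithms are binary.

Let $\delta=c\varepsilon$ for a small absolute constant $c$. We assume $n\ge1/\delta$, since otherwise the strings can be stored. We set
$$H=\lceil\log n\rceil+2,\quad k=20H,\quad M=\lceil\delta^{-4}\rceil,\quad m=2^M,\quad L=\lceil k/\delta^2\rceil,\quad \Lambda=(18mL)^2,$$
$$\kappa=\lceil12\ln(1/\delta)\rceil,\quad t=2\kappa+4,\quad \gamma=\frac{\delta}{6\kappa H},\quad \beta=\frac{\gamma}{3\Lambda},\quad K=\Big\lceil\frac{256k}{\beta^2}\Big\rceil,\quad \Delta=4K(1+\ln n).$$
Then $\Delta=2^{O(\varepsilon^{-4})}\log^8n$, so $\Delta^{O(t)}$ is within the bound of Theorem 1.

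### 2.2 Samples and views

Let $h_1,\dots,h_t:[n]\to[0,1]$ be independent hash functions, each with $k$-wise independent uniform values. The *sample* $\operatorname{smp}_j(W)$ of a set $W$ consists of its $\min(K,|W|)$ elements with the smallest values of $h_j$.

**Lemma 2.1.** *Let $W\neq\emptyset$ and $f:W\to[0,1]$ be independent of $h_j$. With probability at least $1-n^{-10}$, the averages of $f$ over $W$ and over $\operatorname{smp}_j(W)$ differ by at most $\beta$, and, if $|W|\ge K$, the largest hash value in the sample lies in $(1\pm\beta/2)K/|W|$.*

In particular, the sample determines $|W|$ within a factor 2. We apply this lemma and the tail bound (5) of Appendix A at most $n^7$ times in total. This includes an application of the lemma to every interval and every $h_j$. Let $\mathcal E$ be the event that all applications succeed, so that $\Pr[\mathcal E]\ge0.99$.

For a symbol $a$ of $P$, let $N_j^P(a)$ be the set of all $z$ that belong to the $h_j$-sample of the closed interval of $P$ between $a$ and $z$. Then $a\in N_j^P(a)$, and
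$$\operatorname{smp}_j(I)\subseteq N_j^P(a)\quad\text{for every interval } I\ni a \text{ of } P.\tag{1}$$
A *$j$-walk* from $a$ is a sequence $a=a_j,a_{j-1},\dots,a_0$ with $a_{i-1}\in N_i^P(a_i)$. The *view* $V_j^P(a)$ is the subsequence of $P$ formed by the ends of these walks. It is empty if $a$ does not occur in $P$. The same definitions apply to $Q$.

**Lemma 2.2.** *If a subsequence $P'$ of $P$ contains $V_j^P(a)$, then the $j$-walks from $a$ are the same in $P$ and $P'$.*

*Proof.* Suppose that $P'$ contains $N_i^P(z)$. By (1), every interval $I\ni z$ has the same $h_i$-sample as $I\cap P'$, so $N_i^{P'}(z)=N_i^P(z)$. Walks may stand still, so every symbol on a walk belongs to the view. The observation therefore applies at every step. ∎

Thus $V_j^P(a)$ determines the walks from $a$, and it determines $V_{j-1}^P(z)$ for every $z\in N_j^P(a)$. A function of $a$ is *$j$-local* if it can be computed from $a$, $V_j^P(a)$, $V_j^Q(a)$ and the shared randomness. Every $(j-1)$-local function is $j$-local.

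**Corollary 2.3.** *Let $a\in I\cap J$, where $I$ and $J$ are intervals of $P$ and $Q$ delimited by given symbols of the $j$-views of $a$ or by ends of the strings. These views determine $\operatorname{smp}_j(I\cup J)$, which of its members lie in $I\cap J$, and all $(j-1)$-local functions at those members.*

*Proof.* By (1), the views determine $\operatorname{smp}_j(I)$ and $\operatorname{smp}_j(J)$, whose union contains $\operatorname{smp}_j(I\cup J)$. A member of the latter lies in $I$ exactly if it lies in $\operatorname{smp}_j(I)$, and likewise for $J$. If it lies in both, then both of its $(j-1)$-views are known. ∎

### 2.3 Initial reduction

The following lemma reduces relative error to additive error.

**Lemma 2.4.** *There are decompositions $P=P_0a_1P_1\cdots a_rP_r$ and $Q=Q_0a_1Q_1\cdots a_rQ_r$ into cuts $a_i$ and pieces $(P_i,Q_i)$, depending only on $P,Q,h_1,h_2,h_3$, with the following properties.*

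1. *It is 3-local whether a symbol is a cut, a point of a piece (an element of some $P_i\cap Q_i$), or neither. A point of a piece can identify the adjacent cuts in both of its 3-views.*
2. *If $a\in P$ and $V_3^P(a)=V_3^Q(a)$, then $a$ is a cut.*
3. *On $\mathcal E$ we have $\operatorname{lcs}(P,Q)=r+\sum_i\operatorname{lcs}(P_i,Q_i)$ and $\sum_i(|P_i|+|Q_i|)=O(D)$.*

## 3 Approximating a sum of local scores

Let $Z=\{a: V_t^P(a)\ne V_t^Q(a)\}$.

**Theorem 3.** *Let $\sigma:[n]\to[0,1]$ be $t$-local and zero outside $Z$. There is a sketch of $\Delta^{O(t)}$ bits, using fresh randomness in addition to $h_1,\dots,h_t$, from which $\sum_a\sigma(a)$ can be estimated within $\delta D$ with probability at least $0.95$. It can be computed in one pass with $\Delta^{O(t)}$ space and time per symbol.*

### 3.1 The sketching algorithm

Let $\mathcal A^P(a)$ be the set of pairs of $t$-walks from $a$ in which the first walk ends at or before the end of the second, in the order of $P$. This set and $V_t^P(a)$ determine each other. A *feature* of $P$ with *root* $a$ is an element of $\mathcal A^P(a)\times\mathcal A^P(a)$. We write it as a tuple $f\in[n]^{4t+1}$ and give it the code $\sum_i f_i(n+1)^{i-1}$.

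Set $S=\lceil(4000\Delta^t/\delta)^2\rceil$. Let $B$ be a power of two of order $S^2(2\Delta)^{8t}$, with a sufficiently large constant. The bucket of $f$ is $\sum_i g_i(f_i)\bmod B$, where the $g_i$ are drawn independently from a pairwise independent family. Two distinct features collide with probability $1/B$.

There are levels $l=0,\dots,\lceil\log n\rceil$. Level $l$ selects each root with probability $2^{-l}$, pairwise independently. For each level and bucket, the sketch stores the number of features with a selected root in that bucket, and the sum of their codes.

### 3.2 Outline of the analysis

We need two facts, which are proved in Appendix C.

**Lemma 3.1.** *On $\mathcal E$, all sets $N_j^P(a)$ and $N_j^Q(a)$ have size at most $2\Delta$. Moreover, $\mathbb E[|Z|\cdot\mathbf 1_{\mathcal E}]\le\Delta^tD$.*

**Lemma 3.2.** *On $\mathcal E$, the sketch can be computed in one pass with $\Delta^{O(t)}$ space and time per symbol.*

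*Proof of Theorem 3.* Subtract the two sketches. Common features cancel, and the roots of the surviving features are exactly the selected elements of $Z$. If no two survivors on a level collide, the buckets reveal them together with their signs.

The survivors with root $a$ determine both views of $a$. Indeed, those of the form $(\alpha,\alpha)$ give $\mathcal A^P(a)\setminus\mathcal A^Q(a)$ and $\mathcal A^Q(a)\setminus\mathcal A^P(a)$. If, say, $\alpha$ lies in the first set, then the survivors $(\alpha,\alpha')$ list all $\alpha'\in\mathcal A^P(a)$, and $\mathcal A^Q(a)$ follows.

The decoder goes through the levels in decreasing order of $l$. When it first finds more than $S$ roots, it uses the preceding level. If this never happens, it uses level 0. It returns $2^l$ times the sum of $\sigma$ over the roots of the level used.

With probability at least $0.98$, the event $\mathcal E$ holds and $|Z|\le100\Delta^tD$. Fix such an outcome and the resulting $\sigma$. Put $\mu_l=2^{-l}|Z|$, and let $l^*$ be the least level with $\mu_l\le4S$. The number of selected roots from $Z$ has mean $\mu_l$ and variance at most $\mu_l$. Consider four events.

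- No survivors collide on any level $l\ge l^*$. Each root has at most $2(2\Delta)^{4t}$ survivors, so this fails with probability $O(S^2(2\Delta)^{8t}/B)\le0.01$.
- If $l^*>0$, then level $l^*$ has more than $S$ roots. Here $\mu_{l^*}>2S$, so by Chebyshev's inequality this fails with probability at most $2/S$.
- All levels with $\mu_l\le S/2$, including the last one, have at most $S$ roots. This fails with probability at most $\sum 4\mu_l/S^2\le4/S$.
- On all levels with $\mu_l>S/4$, the estimate has error at most $40|Z|/\sqrt S\le\delta D$. The estimate is unbiased with variance at most $|Z|^2/\mu_l$, so this fails with probability at most $1/200$.

Suppose all four hold. Then the decoder reads only levels $l\ge l^*$ and decodes them correctly. It uses either level 0, where the sum is exact, or a level with $\mu_{l-1}>S/2$, where the error is at most $\delta D$. ∎

## 4 Approximating $\operatorname{lcs}(P_i,Q_i)$

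Fix $h_1,h_2,h_3$ and a piece of size $s=|P_i|+|Q_i|$. In this section, points are points of this piece. We add two *sentinels*, directly before and after the piece in both strings. They are cuts or virtual ends of the strings.

Let $\operatorname{dist}(p,z)$ be the sum, over the two strings, of the absolute difference of the positions of $p$ and $z$. If $z$ is a sentinel or lies in both 4-views of $p$, then (1) and Lemma 2.1 give a 4-local estimate $\hat d(p,z)$. On $\mathcal E$ it is within a factor 2 of $\operatorname{dist}(p,z)$.

### 4.1 A tree of disjoint sets

Draw a shared offset $o$ uniformly from $\{0,\dots,M-1\}$, and define the rates $\rho_j=2^{-o}m^{j-H+1}$ for $1\le j\le H-1$. Note that $\rho_1\le1/n$ and $\rho_{H-1}\ge1/m$. A symbol $z$ is *marked* at rate $\rho$ if $h_4(z)\le\rho$. Sentinels always count as marked points.

The *candidates* of a point $p$ at rate $\rho$ are those $z$ with $\hat d(p,z)\le L/\rho$ that are sentinels or marked points in $N_4^P(p)\cap N_4^Q(p)$. We choose two of them, breaking ties by name.

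- Among the $\prec$-minimal candidates $z\succ p$, let $\ell^+(p)$ minimize $\hat d(p,z)$.
- Among the $\prec$-maximal candidates $z\preceq p$, let $\ell^-(p)$ minimize $\hat d(p,z)$.

The pair $(\ell^-(p),\ell^+(p))$ is the *label* of $p$ at rate $\rho$. Labels are 4-local. We *discard* $p$ if its label is undefined at some rate.

The root of the tree is the set of remaining points. For $j\le H-1$, a node of depth $j$ is a class of points with equal labels at $\rho_1,\dots,\rho_j$. The leaves, at depth $H$, are single points. Two internal siblings are *compatible* if their last labels satisfy $\ell_1^+\preceq\ell_2^-$ or $\ell_2^+\preceq\ell_1^-$. Two sibling leaves are compatible if their points are comparable. A set $\Gamma$ of pairwise compatible children of a node is *feasible*.

For a function $\phi$ on nodes write $\phi(\Gamma)=\sum_{Y\in\Gamma}\phi(Y)$, and write $\|\Gamma\|=\sum_{Y\in\Gamma}|Y|$. Define
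$$F(\text{leaf})=1,\qquad F(X)=\max_{\Gamma\text{ feasible at }X}F(\Gamma).$$

Each node $X$ also has intervals $I(X)$ and $J(X)$ that contain it. At the root they are $P_i$ and $Q_i$. An internal child intersects the intervals of its parent with $[\ell^-,\ell^+)$ in each string, and a leaf takes its single point. Let $w(X)=|I(X)|+|J(X)|$. Compatible siblings have disjoint intervals in each string, so
$$w(\Gamma)\le w(X)\quad\text{for every feasible }\Gamma\text{ at }X.\tag{2}$$

**Theorem 4.** *There is a random variable $\nu\ge0$ with $\mathbb E[\nu\mid h_1,h_2,h_3]=O(\delta s)$ such that, on $\mathcal E$, every node has at most $\Lambda$ children and*
$$\operatorname{lcs}(P_i,Q_i)-\nu\le F(\mathrm{root})\le\operatorname{lcs}(P_i,Q_i).$$

The proof is in Appendix D. It shows that the expected loss caused by inversions, summed over *all* dyadic rates, is $O(s/\delta^3)$. The tree uses only a random $1/M$ fraction of these rates.

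### 4.2 Evaluating the tree

**Theorem 5.** *There is a number $u\le1$, computable $t$-locally by every member of the root, such that on $\mathcal E$ we have $\big|u\cdot|\mathrm{root}|-F(\mathrm{root})\big|\le2\delta s$.*

We maintain values $u(X)$, each known to all members of $X$, and put $U(X)=u(X)|X|$. Leaves always have $u=1$. We call $U$ an *$(e,\eta,\zeta)$-estimate* if, for all nodes $X$ and all feasible $\Gamma$ at $X$,
$$U(\Gamma)\le U(X)+\eta\, w(X),\qquad U(X)\le F(X)+e|X|+\zeta\, w(X).\tag{3}$$
Initially $u\equiv1$, which is a $(1,0,0)$-estimate. Round $j=0,\dots,\kappa-1$ uses $e=(11/12)^j$ and $\theta=e/4$. Put $G(X)=U(X)-\theta|X|$. The round has two steps, performed at all internal nodes $X$.

**Step 1.** Use $\operatorname{smp}_{2j+5}(I(X)\cup J(X))$ to estimate the size of each child. A hat denotes a quantity computed from these estimated sizes. Among the children that meet the sample, choose a feasible set $\Gamma_X$ maximizing $\hat G$, with a fixed rule for ties. Let $r=U(X)-U(\Gamma_X)$. Let $q_X$ be $\hat r/(2\theta\widehat{|X|})$ clipped to $[0,1]$, or 0 if the sample misses $X$.

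For $p\in X$ define $T_X(p)\in[0,1]$ recursively. It is 1 at a leaf. Otherwise, if $Y$ is the child containing $p$,
$$T_X(p)=\begin{cases}(1-q_X)\,T_Y(p)&\text{if }Y\in\Gamma_X,\\ 1-q_X&\text{if }Y\notin\Gamma_X.\end{cases}$$

**Step 2.** Let $\tau_X$ be the average of $T_X(p)$ over the members of $X$ in $\operatorname{smp}_{2j+6}(I(X)\cup J(X))$, or 1 if there are none. Set
$$u'(X)=u(X)+\min\{0,\;2\theta\tau_X-\theta\}.$$

By Corollary 2.3, each step increases the locality by one, and all members of $X$ obtain the same result. Step 1 needs only ratios of estimated sizes. It can test compatibility because the views contain the labels of all sampled members in their order. A point $p$ computes $T_X(p)$ from the results of Step 1 at its own ancestors, without further sampling.

**Lemma 4.1.** *On $\mathcal E$, a round turns an $(e,\eta,\zeta)$-estimate into an $(\frac{11}{12}e,\ \eta+6\gamma,\ \zeta+2\gamma H)$-estimate.*

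*Proof.* Fix an internal node $X$ and write $w,q,\Gamma$ for $w(X),q_X,\Gamma_X$. The values of $\theta$ sum to at most 3 over all rounds, so $u$ stays in $[-2,1]$. By Lemma 2.1, the estimated sizes of the children have total error at most $\Lambda\beta w=\gamma w/3$. Hence $\hat r$, $\widehat{|X|}$ and all $\hat G(\Gamma')$ have error at most $\gamma w$. Since $r\ge-\eta w$ by (3), the definition of $q$ gives
$$2\theta q|X|\le r+(\eta+2\gamma)w,\qquad\text{and}\qquad r\le2\theta q|X|+2\gamma w\ \text{ if } q<1.\tag{4}$$

Let $T(X)=\sum_{p\in X}T_X(p)$ and $b=|X|-\|\Gamma\|$. Then $T(X)=(1-q)(b+T(\Gamma))$. Define
$$U^*=\min\{U,\;G+2\theta T\}.$$
By Lemma 2.1, applied to the indicator of $X$ and to $T_X$ extended by zero, $\big|\tau_X|X|-T(X)\big|\le2\beta w$. So the new values satisfy $|U'(X)-U^*(X)|\le\gamma w$. At leaves, $U'=U^*=1$.

*The first inequality of (3).* Let $\Gamma'$ be feasible at $X$. Clearly $U^*(\Gamma')\le U(X)+\eta w$. Next, bound $U^*$ by $G+2\theta T$ on $\Gamma'\cap\Gamma$ and by $U$ on $\Gamma'\setminus\Gamma$. Siblings are disjoint, so $\|\Gamma'\setminus\Gamma\|\le b$. Moreover,
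$$G(\Gamma')\le G(\Gamma)+2\gamma w=G(X)-r+\theta b+2\gamma w.$$
Using $b+T(\Gamma)\le T(X)+q|X|$ and then (4), we get
$$\begin{aligned}U^*(\Gamma')&\le G(\Gamma')+2\theta T(\Gamma)+\theta b\\&\le G(X)-r+2\theta\,(b+T(\Gamma))+2\gamma w\\&\le G(X)+2\theta T(X)+(\eta+4\gamma)w.\end{aligned}$$
Together, the two bounds give $U^*(\Gamma')\le U^*(X)+(\eta+4\gamma)w$. By (2), passing to $U'$ costs another $2\gamma w$.

*The second inequality of (3).* Let $\bar T(X)=|X|-T(X)$, so that $\bar T(X)=q|X|+(1-q)\bar T(\Gamma)$. We claim that a node $X$ of height $y$ satisfies
$$(U-F)(X)\le\tfrac32e\,\bar T(X)+(\zeta+2\gamma y)\,w.$$
This is clear at leaves. At an internal node, $(U-F)(X)$ is at most $e|X|+\zeta w$, and it is also at most $r+(U-F)(\Gamma)$. Average these two bounds with weights $q$ and $1-q$. The claim then follows from (4), the induction hypothesis, (2), and $e+2\theta=\frac32e$.

Since $2\theta=e/2$, the claim gives $2\theta\bar T(X)\ge\frac13\big((U-F)(X)-(\zeta+2\gamma H)w\big)$. Therefore
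$$\begin{aligned}(U^*-F)(X)&\le(U-F)(X)+\theta|X|-2\theta\bar T(X)\\&\le\tfrac23(U-F)(X)+\tfrac e4|X|+\tfrac13(\zeta+2\gamma H)w\\&\le\tfrac{11}{12}e|X|+\big(\zeta+\tfrac23\gamma H\big)w.\end{aligned}$$
Passing to $U'$ costs $\gamma w$. ∎

*Proof of Theorem 5.* After $\kappa$ rounds the values are $(2\kappa+4)$-local and form a $(\delta,\delta/H,\delta)$-estimate. The second inequality of (3) gives $U(\mathrm{root})\le F(\mathrm{root})+2\delta s$. The first inequality and (2) give, by induction, $F(X)\le U(X)+(y\delta/H)\,w(X)$ at height $y$. Thus $F(\mathrm{root})\le U(\mathrm{root})+\delta s$. ∎

## 5 Approximating the Ulam distance in one pass

*Proof of Theorem 1.* Let $u_i$ be the number from Theorem 5 for piece $i$, and let $X_i$ be the root of its tree. Define
$$\sigma(a)=\begin{cases}0&\text{if $a$ is a cut or } a\notin P,\\ 1-\max\{u_i,0\}&\text{if } a\in X_i,\\ 1&\text{otherwise.}\end{cases}$$
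This function is $t$-local. Equal $t$-views imply equal 3-views, so $\sigma$ vanishes outside $Z$ by Lemma 2.4. On $\mathcal E$, the same lemma gives
$$\sum_a\sigma(a)-\big(|P|-\operatorname{lcs}(P,Q)\big)=\sum_i\big(\operatorname{lcs}(P_i,Q_i)-\max\{u_i,0\}|X_i|\big).$$
Since $F\ge0$, replacing $u_i$ by its positive part does not increase its error. By Theorems 4 and 5, the right side is at most $\sum_i(\nu_i+2\delta s_i)$ in absolute value, where $s_i=|P_i|+|Q_i|$. Apply Markov's inequality conditionally on $h_1,h_2,h_3$. Together with $\sum_is_i=O(D)$, it shows that this error is $O(\delta D)$ with probability at least $0.98$.

Each party stores the length of its string and the sketch of Theorem 3. The decoder obtains an estimate $\hat\sigma$ of $\sum_a\sigma(a)$ and returns $\hat D=2\hat\sigma+|Q|-|P|$. With probability at least $0.9$, the error is $O(\delta D)\le\varepsilon D$.

It remains to bound the resources. We abort if the bound $\Delta^{O(t)}$ is exceeded. Hash values can be truncated to $O(MH)$ bits. This preserves all marks and, except with probability $1/\operatorname{poly}(n)$, all comparisons. The length estimates remain within a factor 2. Standard polynomial hash families then have seeds of $\Delta^{O(1)}$ bits.

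A score is evaluated by a recursion of depth $t$ and branching $O(\Delta)$. Finding $\Gamma_X$ is a maximum-weight chain problem in the order $\ell_1^+\preceq\ell_2^-$, or in $\prec$ for leaves, so it takes polynomial time. The bit length of the rational numbers grows by a factor $\Delta^{O(1)}$ per step. Decoding thus takes time $\Delta^{O(t)}$. ∎

## 6 A matching lower bound

Our hard instances are nested block swaps at hidden scales, as in the query lower bound of [NV21]. We show that the choices of scales index the coordinates of Arıkan's polar transform [Ari09]. This allows the information argument used for augmented indexing [MNSW98].

*Proof of Theorem 2.* By appending a common suffix, we may assume $n=2^{d+1}$.

**The transform.** For $z\in\mathbb F_2^{2^d}$ with halves $z^L,z^R$, define coefficients $\hat z_\omega$, $\omega\in\{0,1\}^d$, recursively. For $d=0$ let $\hat z=z$, and otherwise let
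$$\hat z_{1\omega}=\hat z^L_\omega\oplus\hat z^R_\omega,\qquad\hat z_{0\omega}=\hat z^R_\omega.$$
This is a linear bijection. Order the words recursively: $\alpha\omega<\alpha'\omega'$ if $\omega<\omega'$, or if $\omega=\omega'$ and $(\alpha,\alpha')=(1,0)$.

Let $\mathcal D(\omega,c)$ be uniform on the vectors with $\hat z_{\omega'}=0$ for all $\omega'<\omega$ and $\hat z_\omega=c$. Two facts follow directly from the definitions.

- Under $\mathcal D(0\omega,c)$, the halves are independent with law $\mathcal D(\omega,c)$.
- Under $\mathcal D(1\omega,c)$, we draw a uniform bit $c'$, and then the halves are independent with laws $\mathcal D(\omega,c')$ and $\mathcal D(\omega,c'\oplus c)$.

**The permutations.** Alice's permutation $P(x)$ lists the blocks $(2i-1,2i)$ in order, reversing block $i$ if $x_i=1$. Bob's permutation $Q(y,\omega)$ reverses block $i$ if $y_i=1$. It also exchanges the two halves of the list of blocks if $\omega$ starts with 1, and arranges each half recursively according to the rest of $\omega$.

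Let $z=x\oplus y$. A single block contributes $2-z_i$ to a common subsequence. Halves in the same order contribute their sum, and exchanged halves contribute their maximum. Define $\operatorname{val}_\omega(z)\in[1,2]$ by this recursion, with averages in place of sums. If $\omega$ has $h$ ones, then $\operatorname{lcs}(P,Q)=2^{d-h}\operatorname{val}_\omega(z)$.

**The gap.** Let $g=4h+14$. Let $\mathcal W$ be the set of words of length $d$ formed from $h$ copies of $0^g1$ and additional zeros. Then $|\mathcal W|=\binom{d-gh}{h}=\Omega_\varepsilon((\log n)^h)$.

Build a word of $\mathcal W$ from right to left. We maintain numbers $v_0,v_1$ and $\xi$ such that $\mathbb E|\operatorname{val}_\omega-v_c|\le\xi$ under $\mathcal D(\omega,c)$. Initially $(v_0,v_1,\xi)=(2,1,0)$. Prepending a zero preserves the bound, by convexity. After prepending a one, the two expectations are within $2\xi$ of
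$$v_0'=\tfrac12(v_0+v_1),\qquad v_1'=\max\{v_0,v_1\}.$$
The next $g$ zeros average $2^g$ independent copies, so we may take $\xi'=2\xi+2^{-g/2}$. At the end, $|v_0-v_1|=2^{-h}$ and $\xi\le2^{h-g/2}=2^{-h-7}$. Hence $|\operatorname{val}_\omega-v_c|<2^{-h}/4$ with probability at least $31/32$.

A correct output of the protocol determines $\operatorname{lcs}(P,Q)$ within $\varepsilon n$, and thus $\operatorname{val}_\omega$ within $\varepsilon2^{h+1}\le2^{-h}/8$. So the output reveals $c$ with probability at least $2/3-1/32>0.6$.

**The information bound.** Let $x$ be uniform, let $\Pi$ be Alice's message on $P(x)$, and let $R$ be the public randomness. Fix $\omega\in\mathcal W$ and suppose that Bob knows $\hat x_{\omega'}$ for all $\omega'<\omega$. He copies these coefficients into $\hat y$, sets $\hat y_\omega=0$, and draws the remaining ones uniformly. Given $\hat x_\omega$, the vector $x\oplus y$ has law $\mathcal D(\omega,\hat x_\omega)$. Bob therefore predicts $\hat x_\omega$ with probability at least $0.6$. The chain rule and Fano's inequality give
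$$|\Pi|\ge\sum_{\omega\in\mathcal W}I(\hat x_\omega;\Pi\mid\hat x_{<\omega},R)\ge(1-H_2(0.4))\,|\mathcal W|,$$
where $H_2$ is the binary entropy function. ∎

## 7 Conclusion

For every sufficiently small fixed $\varepsilon$, approximating the Ulam distance within $1+\varepsilon$ takes $(\log n)^{\Theta(\log(1/\varepsilon))}$ bits in the sketching, streaming and one-way models. We have not determined the constant in the exponent. The factor $2^{\operatorname{poly}(1/\varepsilon)}$ comes from the spacing of the rates in Section 4.1, and it would have to be reduced for practical use. If substitutions are also allowed at unit cost, our estimate gives only a $(2+\varepsilon)$-approximation, and we leave an approximation scheme for that variant open.

## A Preliminaries

**Proposition A.1** [BR94]. *Let $j\ge4$ be even, and let $X$ be a sum of $j$-wise independent variables in $[0,1]$ with $\mathbb EX=\mu$. For every $y>0$,*
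$$\Pr[|X-\mu|\ge y]\le8\Big(\frac{j\mu+j^2}{y^2}\Big)^{j/2}.$$

For $j=k$, $0<\xi\le1$ and $A\ge\max\{\mu,8k/\xi^2\}$, this gives
$$\Pr[|X-\mu|\ge\xi A]\le2^{3-k}.\tag{5}$$

We also use the standard one-sided maximal inequality.

**Lemma A.2.** *In a finite sequence of nonnegative numbers with sum $y$, at most $y/\lambda$ indices are the left end of an interval with average greater than $\lambda$. The same holds for right ends.*

*Proof.* Repeatedly take the leftmost such index that is not yet covered, together with its interval. The chosen intervals are disjoint and cover all such indices. Their total length is at most $y/\lambda$. ∎

## B Omitted details from Section 2

*Proof of Lemma 2.1.* If $|W|<K$, the sample is $W$. Otherwise let $\tau_\pm=\min\{1,(1\pm\beta/2)K/|W|\}$. For each of the two thresholds, consider the number of elements with hash value below it and the sum of $f$ over these elements. By (5) with $A=2K$ and $\xi=\beta/8$, all four quantities are within $\beta K/4$ of their means, except with probability $2^{5-k}\le n^{-10}$.

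The $K$-th smallest hash value then lies in $[\tau_-,\tau_+]$, and the sum of $f$ over the sample lies between the two threshold sums. It is therefore within $3\beta K/4$ of $K$ times the average of $f$. ∎

*Proof of Lemma 2.4.* Let $A_0$ be the set of all points. For $j=1,2$, say that $z$ *supports* $a$ if $z\in A_{j-1}\cap N_j^Q(a)$ and $z$ is equal or comparable to $a$. Let $A_j$ consist of those $a\in A_{j-1}$ such that, for every closed interval $I$ of $P$ with endpoint $a$, at least $2/3$ of $\operatorname{smp}_j(I)$ supports $a$.

By (1), these samples are exactly the samples of the intervals with endpoint $a$ in the subsequence $N_j^P(a)$. So membership in $A_j$ is $j$-local. If $a\in P$ has equal $j$-views, then $a\in A_j$, by induction on $j$. We call the elements of $A_2$ *anchors*.

*The set $A_1$ is a chain.* Suppose that $a,a'\in A_1$ are inverted, and let $I$ be the closed interval between them in $P$. No element of $I$ can support both. But each is supported by $2/3$ of the same sample, a contradiction.

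*Few symbols are not anchors.* For a chain $C$ let $\operatorname{miss}(C)=|P|+|Q|-2|C|$. Let $C\subseteq A_{j-1}$ be a chain independent of $h_j$. By Lemma A.2, all but $20\operatorname{miss}(C)$ elements $a\in C$ have the property that $C$ has density at least $0.9$ in every interval of $P$ or $Q$ with endpoint $a$.

Fix such an $a$ and an interval $I$ of $P$ with endpoint $a$. Let $J$ be the shortest interval of $Q$ containing $C\cap I$. Then $a$ is an endpoint of $J$, we have $C\cap J=C\cap I$, and $|J|\ge0.9|I|$. On $\mathcal E$, at least a $0.8$ fraction of each of $\operatorname{smp}_j(I)$ and $\operatorname{smp}_j(J)$ lies in $C$. These two parts are initial segments of $C\cap I$ in hash order, so they share at least $0.72\min\{K,|I|\}$ elements. All shared elements support $a$.

Hence $a\in A_j$, and $\operatorname{miss}(A_j)\le41\operatorname{miss}(C)$. Taking for $C$ first a longest chain and then $A_1$ gives $\operatorname{miss}(A_2)\le41^2D$.

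*On $\mathcal E$, every longest chain $C$ contains every anchor.* Suppose an anchor $a$ is not in $C$. Let $I\ni a$ be the maximal interval of $P$ that avoids $C\cap A_1$. By Lemma 2.1, $A_1$ has a strict majority in the part of $I$ up to and including $a$, and in the part from $a$ on. It thus has a strict majority in $I$.

Since $C\cap I$ avoids $A_1$, we get $|A_1\cap I|>|C\cap I|$. The interval $I$ is delimited by elements of $C\cap A_1$ or by ends of the string, and $A_1$ is a chain. Replacing $C\cap I$ by $A_1\cap I$ therefore gives a longer chain, a contradiction.

*The decomposition.* Start with $(I,J)=(P,Q)$. If $\operatorname{smp}_3(I\cup J)$ contains no anchor, then $(I,J)$ is a piece. Otherwise make all sampled anchors cuts, split both intervals at them, and recurse on corresponding parts. Since the anchors form a chain, $I$ and $J$ always contain the same anchors.

By Corollary 2.3, a symbol can follow this recursion for as long as it lies in both intervals. It sees the cuts in both views, and it notices when it becomes a cut or falls into non-corresponding parts. This proves property 1.

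If $a\in P$ has equal 3-views, then every element of $N_3^P(a)=N_3^Q(a)$ has equal 2-views and is an anchor. So every pair containing $a$ is split, and $a$ lies on the same side of each cut in both strings. Eventually $a$ becomes a cut, which proves property 2.

On $\mathcal E$, all cuts lie on a longest chain, which gives the identity in property 3. By Lemma 2.1, applied to all unions of two intervals, a piece of size $s$ contains at most $\beta s\le s/4$ anchors. At least half of its symbol occurrences are therefore not anchors. The sizes of the pieces sum to at most $2\operatorname{miss}(A_2)=O(D)$. ∎

## C Omitted details from Section 3

*Proof of Lemma 3.1.* On $\mathcal E$, if $z\in N_j^P(a)$ is $y$ positions away from $a$, then
$$h_j(z)\le 2K/(y+1).\tag{6}$$
The sum of $2K/(y+1)$ over all positions is at most $\Delta$. By (5), at most $2\Delta$ symbols $z$ satisfy (6) for given $a$ and $j$. The same holds in $Q$.

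Fix a longest chain $C$. If all $t$-walks from a point $a$, in both strings, end in $C$, then by Lemma 2.2 both views equal the view of $a$ in the string $C$. A symbol outside $C$ is the end of its own constant walk. So $|Z|$ is at most the number of walks that end at one of the $D$ symbol occurrences outside $C$.

Fix such an end. The hash functions are independent, so the expected number of sequences with this end that satisfy (6) at every step is at most $\Delta^t$. ∎

*Proof of Lemma 3.2.* Suppose that a prefix with last symbol $z$ has been read. We store the subsequence $\Phi=\bigcup_jN_j(z)$, computed within the prefix. It has at most $2t\Delta$ symbols. The *class* of a symbol $a$ of the prefix consists of the first symbol of $\Phi$ at or after $a$, and a bit that says whether this symbol is $a$. There are at most $4t\Delta$ classes.

Let $z'$ be the next symbol. By (1), $\Phi$ and the class of $a$ determine $\operatorname{smp}_j([a,z])$, and hence $\operatorname{smp}_j([a,z'])$. So they determine whether $z'\in N_j(a)$ and whether $a\in N_j(z')$. The new set $\Phi$ can be computed from $\Phi\cup\{z'\}$ and is contained in it. Thus the new class of $a$ is a function of its old class.

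A feature is an assignment of symbols to $4t+1$ coordinates, subject to constraints on pairs of coordinates. Each constraint is a step of a walk or one of the two order conditions. Fix a level. A *partial feature* assigns symbols of the prefix to some coordinates, satisfies all constraints among them, and has a selected root if the root is assigned.

Group the partial features by their set of assigned coordinates, the classes of the assigned symbols, and the partial sum $\sum g_i(f_i)\bmod B$. For each group, store its size and the sum of its partial codes. There are at most $(4t\Delta+1)^{4t+1}B=\Delta^{O(t)}$ groups, with counters of $O(t\log n)$ bits.

Each partial feature of the longer prefix arises uniquely from one of the shorter prefix by assigning $z'$ to a possibly empty set of free coordinates. Whether this is allowed, the resulting group, and the increase of the code depend only on $z'$, that set and the old group. So the table can be updated in time $\Delta^{O(t)}$. At the end, summing the groups with all coordinates assigned, bucket by bucket, gives the sketch. ∎

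## D Omitted details from Section 4

By (5), on $\mathcal E$ every interval of length at most $8mL/\rho$ contains at most $16mL\le K$ symbols with $h_4\le\rho$, for each rate $\rho$. Consequently, every marked point within distance $L/(2\rho)$ of $p$ is a candidate of $p$.

Fix a longest chain $c_1\prec\dots\prec c_v$ of the piece, and let $c_0,c_{v+1}$ be the sentinels. For $1\le j\le v$, call $c_j$ *dense* if $\operatorname{dist}(c_j,c_l)\le|j-l|/\delta$ for all $0\le l\le v+1$. Distances add along a chain, and $\operatorname{dist}(c_0,c_{v+1})=s+2$. By Lemma A.2, all but $O(\delta s)$ points of the chain are dense.

For a dense point $p$ and a rate $\rho$, let $c^-\preceq p\prec c^+$ be consecutive marked elements of $c_0,\dots,c_{v+1}$. Let $R$ be the larger of their distances from $p$. We call $p$ *fine* at rate $\rho$ if

- $R\le L/(2\rho)$, and
- $p$ and all marked points within distance $4R$ of $p$ form a chain.

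### D.1 Fine points are compatible

**Lemma D.1.** *On $\mathcal E$, if $p\prec p'$ are both fine at rate $\rho$, then their labels at this rate exist, and they are equal or satisfy $\ell^+(p)\preceq\ell^-(p')$.*

*Proof.* Let $Y$ be the set of marked points $z$ with $c^-\preceq z\preceq c^+$. They lie within distance $2R$ of $p$, so they form a chain with $p$. They then lie within distance $R$ of $p$ and are candidates.

Let $y$ be the least element of $Y$ above $p$. It is a minimal candidate above $p$, and $\hat d(p,y)\le2R$. So $\ell^+(p)$ exists and lies within distance $4R$. It is therefore comparable with $y$, and minimality gives $\ell^+(p)=y$. In the same way, $\ell^-(p)$ is the greatest element of $Y$ that is at most $p$.

If $p$ and $p'$ have the same $c^\pm$, their labels are pairs of consecutive elements of the same chain $Y$, and the claim follows. Otherwise $\ell^+(p)\preceq c^+(p)\preceq c^-(p')\preceq\ell^-(p')$. ∎

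### D.2 Most dense points are fine

Assume that there is a dense point, and let $\lambda(z)$ be the distance from $z$ to a nearest one. We write each inverted pair once, as $(z,z')$ with $\lambda(z)\ge\lambda(z')$. If one member is dense, it is $z'$, since dense points are comparable.

**Lemma D.2.** *Summing over inverted pairs $(z,z')$ and dense points $p$,*
$$\sum_{(z,z'):\,z'\text{ dense}}\frac1{\operatorname{dist}(z,z')}\le\frac{8s}\delta,\qquad\sum_{(z,z')}\ \sum_p\frac1{\operatorname{dist}(p,z)^2}\le\frac{40s}\delta.$$

*Proof.* Let $\lambda=\lambda(z)\ge1$, and let $c_j,c_l$ be dense points nearest to $z,z'$. Their positions differ by at least $|j-l|$ in both strings, in the same direction. If $|j-l|>2\lambda$, then $z$ and $z'$ would be comparable. So $|j-l|\le2\lambda$, and
$$\operatorname{dist}(z,z')\le2\lambda+2\lambda/\delta\le4\lambda/\delta.$$
Each $z$ thus has at most $8\lambda/\delta$ partners $z'$. A partner contributes at most $1/\lambda$ to the first sum. Since points have distinct positions in $P$, it contributes at most $\sum_{y\in\mathbb Z}\max\{\lambda,|y|\}^{-2}\le5/\lambda$ to the second. ∎

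**Lemma D.3.** *The expected number of dense points that fail to be fine at one of the rates $\rho_1,\dots,\rho_{H-1}$ is $O(\delta s)$.*

*Proof.* Fix a dense point $p$, a rate $\rho$ and $y>0$. If $R\ge y$, then on one side of $p$ the nearest $\lceil\delta y\rceil-1$ elements of the fixed chain are all unmarked. Proposition A.1 with $j=6$ gives
$$\Pr[R\ge y]=O\big((1+\rho\delta y)^{-3}\big).\tag{7}$$
This also holds conditionally on at most two given points being marked. Indeed, the other hash values remain $(k-2)$-wise independent, and the event for a side is impossible if a given point is among its elements.

By (7), the probability that $R>L/(2\rho)$ at some rate is $O(H(\delta L)^{-3})=O(\delta)$.

The chain condition can fail in two ways. First, $p$ may be inverted with a marked point $z$ within distance $4R$. Second, an inverted pair $(z,z')$ of marked points may lie within distance $4R$. Put $x=\delta\operatorname{dist}(p,z)/4$. By (7), for given points these events have probability $O(\rho(1+\rho x)^{-3})$ and $O(\rho^2(1+\rho x)^{-3})$, respectively. Their sums over all powers of two $\rho\le1$ are $O(1/x)$ and $O(1/x^2)$.

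Each power of two is one of the rates with probability at most $1/M$, independently of $h_4$. By Lemma D.2, the expected number of these failures is
$$O\Big(\frac1M\Big(\frac s{\delta^2}+\frac s{\delta^3}\Big)\Big)=O(\delta s).\qquad∎$$

*Proof of Theorem 4.* If two siblings are compatible, all points of one precede all points of the other. By induction, every node $X$ contains a chain of length $F(X)$. This proves the upper bound.

Let $C'$ be the set of dense points that are fine at every rate, and let $\nu=v-|C'|$. Then $\mathbb E\nu=O(\delta s)$ by Lemma D.3. By Lemma D.1, on $\mathcal E$ no point of $C'$ is discarded, and the children of any node that meet $C'$ form a feasible set. Induction gives $F(X)\ge|X\cap C'|$, which proves the lower bound.

It remains to count children. A node with last label at rate $\rho$ has $|I(X)|\le4L/\rho$. At depth $H-1$ it therefore has at most $4mL$ children. At smaller depth, the labels of its children are pairs of points marked at rate $\rho'=m\rho$, within $2L/\rho'$ positions of $I(X)$. They lie in an interval of length at most $8mL/\rho'$. The same holds at the root with $\rho'=\rho_1\le1/n$. Including the sentinels, there are at most $(16mL+2)^2\le\Lambda$ possible labels. ∎
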